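# Twin-width under updates: FO model checking in polylogarithmic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonnet, Kim, Thomassé, and Watrigant proved that first-order (FO) model checking takes linear time on graphs given with a contraction sequence of bounded width. We show that the truth of an FO sentence can be maintained under edge insertions and deletions in polylogarithmic expected amortized time, as long as the twin-width remains bounded. The algorithm is given neither a contraction sequence nor a bound on the twin-width, and its answers are always correct. The same holds on every class of bounded flip-width, and hence on classes of bounded merge-width or bounded expansion.

## 1 Introduction

The main algorithmic result on twin-width is a theorem of Bonnet, Kim, Thomassé, and Watrigant [5]. Given an $n$-vertex (di)graph together with a sequence of $d$-contractions, one can decide an FO sentence $\varphi$ in time $f(d,|\varphi|)\cdot n$. The proof is a dynamic programming along the sequence. It therefore needs a witness, which no known efficient algorithm provides, and it applies to a fixed graph. We remove both restrictions at a polylogarithmic cost.

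### 1.1 FO model checking, static and dynamic

The theorem of [5] was extended to query answering and enumeration by Gajarský, Pilipczuk, Przybyszewski, and Toruńczyk [14], and to bounded merge-width by Dreier and Toruńczyk [10]. Both results require a decomposition. Recently, Dreier, Mählmann, and Toruńczyk [9], building on joint work with Pilipczuk [8], solved FO model checking in time $O(n^{3+\varepsilon})$ on every monadically dependent class. This covers bounded twin-width without a witness.

Less is known when the graph changes. FO sentences can be maintained in constant time on graphs of bounded degree [3]. Monadic second-order sentences can be maintained in logarithmic amortized time for bounded treewidth [15], and in subpolynomial amortized time for bounded rank-width [16]. On classes of bounded expansion, there are data structures for subgraph counting [11] and for domination and independence problems [6]. The latter paper points out that dynamic FO model checking has resisted progress on these classes. We know of no published polylogarithmic bound for all of FO, even on planar graphs.

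Our graphs may carry vertex colors. An *update* inserts or deletes one edge, or changes the colors of one vertex. Our main result is the following.

**Theorem 1.** *There is a Las Vegas algorithm that, given a (di)graph $G$ with $n$ vertices and $m$ edges and an FO sentence $\varphi$, maintains whether $G\models\varphi$ under updates. If $G$ has twin-width at most $d$ at all times, then the initialization and the first $t$ updates take expected total time*
$$(n+m+t)\cdot\Big((\log n)^{2^{O(|\varphi|)}}+f(d,|\varphi|)\Big),$$
*where $f$ is computable. The algorithm does not know $d$.*

The bound holds even if the updates depend on the past random choices of the algorithm. Note that the exponent of $\log n$ does not depend on $d$, and that the non-elementary term $f$ is only additive.

The same algorithm works for flip-width [18]. Bounded flip-width generalizes bounded twin-width, bounded expansion, and bounded merge-width [10, 18].

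**Theorem 2.** *If $G$ stays in a class $\mathcal C$ of graphs of bounded flip-width, then the bound of Theorem 1 holds with $f(d,|\varphi|)$ replaced by a constant depending on $\mathcal C$ and $\varphi$.*

A nearly logarithmic cost is to be expected. Tree orders have bounded twin-width, and "the query vertex has a marked ancestor" is an FO sentence. Hence our problem contains the marked ancestor problem, which has an $\Omega(\log n/\log\log n)$ cell-probe lower bound [1]. We do not match this bound: our exponent depends on $\varphi$, and our running time is expected and amortized.

**Roadmap for the proof of Theorem 1.** Fix a set $T$ of *terminals*. The first quantifier of $\varphi$ only needs one vertex of each type over $T$. The second only needs one vertex of each type over the vertices kept so far, and so on. We call the result a *saturated chain*. It plays the role of the reducts of [5]. It has size $O(|T|)$ when the twin-width is bounded, and it remains valid under updates inside $T$.

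We maintain $O(\log n)$ nested chains, at geometrically decreasing scales. The last one is small enough for brute force. To compute each chain from the previous one, we add a few terminals so that a *flip* of the previous chain has polylogarithmic degree. Types can then be computed locally.

The difficulty is that one update adds several vertices to a chain. If each of them caused several additions to the next chain, the cost would be exponential in the number of levels. Two ingredients prevent this.

- Only a polylogarithmically small fraction of the added vertices lead to new terminals. These terminals are passed back to all earlier levels.
- We compute types *exactly*, rather than through a local refinement of higher quantifier rank. A representative is thus added only when its type in $G$ is really new.

Nested parameter sets with flips between consecutive scales appear in the static decompositions of [8]. Periodically rebuilding a hierarchy of terminal sets is standard for dynamic vertex sparsifiers [7].

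### 1.2 Organization of the paper

Section 2 introduces flips and saturated chains. Section 3 bounds the number of types, and is the only place where twin-width and flip-width are used. Sections 4, 5, and 6 give three data structures, for comparing neighborhoods, maintaining flips, and maintaining types. Section 7 assembles them, and Section 8 lists open questions.

## 2 Preliminaries

### 2.1 Graph definitions and notations

We write $V=V(G)$ and assume $n\geq4$. Logarithms are in base 2, and we work on a word RAM. We let $E(u,v)\in\{0,1\}$ be the entries of the adjacency matrix, and $N(v)$ be the neighborhood of $v$. The *trace* of $v$ on $U$ is $N(v)\cap U$. A vertex *distinguishes* $u$ and $v$ if it is adjacent to exactly one of them.

The *twin-width* of $G$ is the least $d$ such that the partition of $V$ into singletons can be coarsened to $\{V\}$, merging two parts at a time, with every part always complete or anticomplete to all but at most $d$ other parts. Colors are ignored in this definition.

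We only treat undirected graphs. A digraph is encoded on three colored copies $v,v^+,v^-$ of each vertex, with edges $vv^+$ and $vv^-$, and an edge $u^+v^-$ for each arc $uv$. One update remains one update, and $|\varphi|$ grows by a constant factor. The twin-width remains bounded, as one sees by performing each contraction in the three copies in turn.

Let $T\subseteq W\subseteq V$. In the partition $\mathcal P_T$ of $W$, the vertices of $T$ are singletons and the other vertices are grouped by their trace on $T$. A *block* is a product of two, possibly equal, parts. A *$T$-flip* of $G[W]$ is a symmetric $0,1$-matrix $F$ indexed by $W$ such that $E+F$ is constant modulo 2 on every block. We view $F$ as a graph, possibly with loops, and write $F(v)$ for the neighborhood of $v$ in it.

### 2.2 Types and saturated chains

We assume that $\varphi=Q_1x_1\dots Q_qx_q\,\varphi^*$ is prenex with $q\geq1$, and we discard the colors that do not occur in it.

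Let $U\subseteq V$. We write $\bar a\equiv^U_0\bar b$ if $a_i\mapsto b_i$, together with the identity on $U$, is a partial isomorphism of $G$. We write $\bar a\equiv^U_{k+1}\bar b$ if for every $c$ there is $c'$ with $\bar ac\equiv^U_k\bar bc'$, and conversely. This is the Ehrenfeucht–Fraïssé game in which every vertex of $U$ is a constant. Equivalent tuples satisfy the same formulas of quantifier rank $k$ with parameters in $U$. The classes of $\equiv^U_k$ on single vertices are the *$k$-types over $U$*.

The next observation is immediate from the definition of $\equiv_0^U$.

**Observation 3.** *Enlarging $U$ refines $\equiv^U_k$. An update whose vertices lie in $U$ does not change $\equiv^U_k$.*

We say that $G$ has *type growth at most $C$* if, for every $U\subseteq V$, there are at most $C(|U|+1)$ $q$-types over $U$. A chain $U_0\subseteq\dots\subseteq U_q\subseteq V$ is *saturated* if, for every $j\in[q]$, the set $U_j$ meets every $(q-j)$-type over $U_{j-1}$.

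**Lemma 4.** *Let $U_0\subseteq\dots\subseteq U_q$ be saturated.*

1. *$G\models\varphi$ if and only if $\varphi$ holds when each $x_j$ ranges over $U_j$.*
2. *Let $U\subseteq U_j$, and let $\bar a,\bar b$ be tuples from $U_j$. Then $\bar a\equiv^U_{q-j}\bar b$ if and only if Duplicator wins the same game with its successive rounds restricted to $U_{j+1},\dots,U_q$.*

*Proof.* Let $j<q$. Every $c\in V$ satisfies $c\equiv^{U_j}_{q-j-1}c'$ for some $c'\in U_{j+1}$. Hence $\bar ac\equiv^U_{q-j-1}\bar ac'$ whenever $\bar a$ and $U$ lie in $U_j$. So restricting the next quantifier, or the next round, to $U_{j+1}$ does not change the set of possible outcomes. Both items follow by downward induction on $j$. ∎

### 2.3 Conventions on running times

From Section 4 on, we fix an integer $C\geq1$. Our time bounds assume that $G$ has type growth at most $C$ at all times. We write $\tilde O(x)$ for $x\cdot(C\log n)^{2^{O(|\varphi|)}}$.

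Updates are grouped into *phases* of length between $n$ and $2n$. We set $\gamma=q+10$. Along the way we designate some *bad events*, each of probability at most $n^{-\gamma}$. Correctness will depend neither on $C$ nor on the bad events.

## 3 Counting types

For a single formula with parameters from $U$, a linear bound on the number of types in graphs of bounded twin-width is proved in [14]. For $q$-types over $U$, a polynomial bound on monadically dependent classes is proved in [9]. We need a linear bound for $q$-types.

### 3.1 Bounded twin-width

We use the following facts from [5, Section 5]. A matrix is *mixed* if it has two distinct rows and two distinct columns. Every mixed matrix contains a *corner*, that is, a mixed submatrix on two consecutive rows and two consecutive columns. If $G$ has twin-width at most $d$, then $V$ can be ordered so that the adjacency matrix has no division into $t\times t$ mixed zones, for some $t=O(d)$.

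**Theorem 5.** *Graphs of twin-width at most $d$ have type growth bounded by a computable function of $d$ and $|\varphi|$.*

*Proof.* Order $V$ as above, and call *gap* the place between two consecutive vertices. Let $\Gamma$ be the symmetric $0,1$-matrix indexed by the gaps, with a 1 at the center of each corner. If $\Gamma$ had a division into $2t\times2t$ nonzero zones, then every other row-part and column-part would yield a division of the adjacency matrix into $t\times t$ mixed zones. By the Marcus–Tardos theorem [17], there is thus a computable integer $c=c(d)$ such that every $s\times s$ division of $\Gamma$ has at most $cs$ nonzero zones.

A set of gaps, called *cuts*, divides $V$ into intervals. It also divides the gaps into *segments*: each cut is a segment, and so is the set $B^\circ$ of gaps inside an interval $B$, if it is nonempty. The *weight* of a set $I$ of gaps is the number of segments $J$ such that $\Gamma$ is nonzero on $I\times J$. Adding cuts never decreases a weight.

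**Choosing the cuts.** Given $U$, start with the at most $2|U|$ gaps next to a vertex of $U$. While some $B^\circ$ has weight more than $16c$, cut $B$ at the first gap $g$ such that the gaps of $B^\circ$ up to and including $g$ have weight at least $8c$. The gaps of $B^\circ$ from $g$ on also have weight at least $8c$.

After $h$ such steps, at least $h$ intervals have weight at least $8c$ when their bounding cuts are included. Each segment is counted for at most two intervals, and there are at most $4|U|+2h+1$ segments. Thus $8ch\leq2c(4|U|+2h+1)$, which gives $h\leq2|U|$. We end with at most $4|U|+1$ intervals, and each $B^\circ$ has weight at most $16c$.

**Cells.** *Join* two, possibly equal, intervals $B,B'$ if $\Gamma$ is nonzero on $B^\circ\times B'^\circ$. This graph on the intervals has degree at most $16c$. Partition each $B$ into *cells* according to the trace on the union of the intervals not joined to $B$.

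This union splits into at most $16c+1$ ranges of columns, none of which forms a corner with the rows of $B$. On each range, these rows are all equal or all constant. So $B$ has at most $2^{16c+1}$ cells. If $B$ and $B'$ are not joined, adjacency is constant between any cell of $B$ and any cell of $B'$. Each vertex of $U$ is an interval joined to nothing, so cells determine traces on $U$.

**Types.** Let $Z$ be the union of the intervals at distance at most $2^q$ from $B$. Color $G[Z]$ additionally by its cells, whose number is bounded. Suppose that $x,x'\in B$ are equivalent in the $q$-round game on this colored graph. We claim that $x\equiv^U_qx'$.

Call the initial pair of pebbles *local*. In round $i$, if Spoiler plays in an interval at distance at most $2^{q-i}$ from that of a local pebble, Duplicator follows her strategy on $G[Z]$ and the new pair is local. Otherwise she answers with the same vertex. She always answers in the same cell. After round $i$, the intervals of local and non-local pebbles are at distance more than $2^{q-i}$. At the end they are therefore distinct and not joined, and Duplicator wins.

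Hence each of the at most $4|U|+1$ intervals meets a computably bounded number of $q$-types over $U$. ∎

### 3.2 Bounded flip-width

This subsection is only needed for Theorem 2. A *$k$-flip* of $G$ is obtained by partitioning $V$ into at most $k$ parts and complementing the adjacency between some pairs of, possibly equal, parts. We use three known facts, for a class $\mathcal C$ of bounded flip-width.

**(a) Absence of hideouts [18].** For every $R$ there is $k$ with the following property. For all $G\in\mathcal C$, $M\geq1$, and $A\subseteq V$ with $|A|>M$, some $k$-flip of $G$ has more than $M$ vertices of $A$ that are each within distance $R$ of at most $M$ vertices of $A$.

**(b) Definability of types [12, Theorem 14].** The class $\mathcal C$ is monadically dependent [18], so every formula $\theta(\bar x;\bar y)$ has bounded VC-dimension on its colorings. Consequently there is a formula $\psi_\theta(\bar y;\bar z)$ such that, for all $\bar a$ and all $U$ with $|U|\geq2$, some tuple $\bar c$ from $U$ satisfies $\theta(\bar a;\bar b)\leftrightarrow\psi_\theta(\bar b;\bar c)$ for all $\bar b$ from $U$.

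**(c) Gaifman locality [13].** For all $h,p$ there is $D\geq1$ such that, for any fixed set of colors, tuples of length at most $p+1$ can be assigned one of finitely many *local types* with two properties. In a given graph, the local type determines the formulas of rank $h$ that hold. If $\bar a$ and $\bar b$ are at distance more than $D$, their local types determine that of $\bar a\bar b$.

**Theorem 6.** *Every class of bounded flip-width has bounded type growth.*

*Proof.* We may assume $|U|\geq2$, and we mark $U$ with a new color. Two tuples are *$(h,p)$-equivalent over $A$* if they satisfy the same formulas of rank $h$ with at most $p$ parameters from $A$.

First, for each $k$ and each tuple length, there are $h,p$ such that $(h,p)$-equivalence over $U$ implies $\equiv^U_k$. This is clear for $k=0$. Suppose that $(h,p)$ works for $k$ and tuples with one more entry. Let $\Theta$ be the finite set of formulas $\theta(\bar x,x;\bar y)$ of rank $h$ with $|\bar y|=p$, up to equivalence. Given $\bar aa$, choose tuples $\bar c_\theta$ by (b). Then $\bar a$ satisfies
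$$\exists x\bigwedge_{\theta\in\Theta}\forall\bar y\in U\ \big(\theta(\bar x,x;\bar y)\leftrightarrow\psi_\theta(\bar y;\bar c_\theta)\big).$$
This formula has bounded rank and boundedly many parameters. If $\bar b$ satisfies it with witness $b$, then $\bar aa\equiv^U_k\bar bb$. This proves the induction step.

It remains to show that there are $O(|A|+1)$ classes of $(h,p)$-equivalence of single vertices over any set $A$. For large $A$, we find $u\in A$ whose removal loses only $O(1)$ classes. A related use of locality appears in [4].

Take $D$ from (c), and $k$ from (a) with $R=2(p+1)D$. Consider local types in $k$-flips colored additionally by their parts. For a given flip, they determine the formulas of rank $h$ that hold in $G$. A *signature* consists of the local type of a tuple of length at most $p$ and one integer in $[0,R]$ for each entry. Let $M$ be $p$ times the number of signatures.

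If $|A|\leq M$, there are $O(1)$ classes. Otherwise (a) gives a flip and a set $Y\subseteq A$ of $M+1$ vertices. Let $\delta(v)$ be the distance from $v$ to $Y$ in this flip. Call $x$ *near* if $\delta(x)\leq(p+1)D$, and *far* otherwise.

The set $A_0=\{a\in A:\delta(a)\leq R\}$ has at most $M(M+1)$ vertices. For any $\bar a\in A^p$, one of the $p+1$ ranges $(jD,(j+1)D]$ with $p+1\leq j\leq2p+1$ contains no $\delta(a_i)$. This splits $\bar a$ into a tuple from $A_0$ and a remainder, which is at distance more than $D$ from that tuple and from every near vertex. So the class of a near vertex $x$ is determined by the local types of the tuples $x\bar b$ with $\bar b$ from $A_0$. Near vertices thus form $O(1)$ classes.

The signature of a tuple from $A_0$ is given by its local type and its values of $\delta$. Select one tuple for each realized signature, and let $u\in Y$ be in no selected tuple. Given $\bar a\in A^p$, choose $0\leq j\leq p$ such that $(jD,(j+1)D]$ contains no $\delta(a_i)$. Replace the subtuple of entries with $\delta\leq jD$ by the selected tuple with the same signature. The resulting tuple $\bar a'$ avoids $u$, and $x\bar a$ and $x\bar a'$ have the same local type for every far $x$. Hence far vertices that are equivalent over $A\setminus\{u\}$ are equivalent over $A$. Induction on $|A|$ concludes the proof. ∎

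## 4 Comparing neighborhoods in a changing graph

As $G$ may be dense, we cannot afford to scan neighborhoods. We instead combine orders of low crossing number, in the sense of Welzl [19], with the logarithmic method [2].

Let $\bot$ be an extra isolated vertex. An *item* is a pair $(y,y')$ from $V\cup\{\bot\}$. It is *active* for a pair $(w,z)$ if
$$E(w,y)-E(z,y)-E(w,y')+E(z,y')\neq0.\tag{1}$$
Thus $(y,\bot)$ is active for $(w,z)$ when $y$ distinguishes $w$ and $z$, and $(y,y')$ is active for $(w,\bot)$ when $w$ distinguishes $y$ and $y'$.

**Lemma 7.** *During a phase, one can maintain lists of items, in which each vertex of $V$ occurs $O(\log n)$ times overall, under the following operations: updating $G$, appending or deleting an item, and finding the first item after a given position of a list that is active for a given pair.*

*Barring bad events, each operation takes amortized time $\tilde O(1)$. The setup takes time $\tilde O(n)$ from the structure of the previous phase, or $\tilde O(n+m)$ from adjacency lists.*

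*Proof.* We store the adjacency matrix as a signed sum of $O(\log n)$ *terms*. A term is a $0,1$-matrix supported on some $B\times B$. It comes with $O(\log n)$ linear orders on $B$, and each of its rows is stored as a union of $\tilde O(1)$ intervals in one of these orders.

**Queries.** Sum the square of the left side of (1) over a range of positions of a list. After expansion, this is a signed sum of $\tilde O(1)$ counts. Each counts the items in that range with a specified entry in one interval and a specified entry in another.

These are three-dimensional orthogonal range counts. We keep a dynamic range tree [20] for each list, each pair of orders, and each choice of entries. The sum is zero exactly when the range has no active item, so binary search answers the query. Registering a new order on $B$ takes time $\tilde O(|B|)$.

**Building a term.** Suppose that we can query a graph of type growth at most $C$, and that we want a term for its restriction to $B$. Set $R=B$ and repeat the following round until $R$ is empty. List $R$ in random order. Sort $B$ lexicographically by trace on this list. For each two consecutive vertices of $B$, list the vertices of $R$ that distinguish them. Also list the neighbors in $R$ of the first vertex of $B$.

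It is a bad event that two vertices agree on the first $p$ vertices of $R$, while more than $\gamma|R|\log n/p$ vertices of $R$ distinguish them. At most $C(2p+1)$ consecutive pairs first differ at a position in $(p,2p]$, by the bound on type growth. Summing over the powers of two $p$, the lists have total size $O(\gamma C|R|\log^2n)$.

By symmetry of $E$, these lists give the endpoints of the intervals forming $N(y)\cap B$, for all $y\in R$. Assign the current order to the $\lceil|R|/2\rceil$ vertices of $R$ with the fewest intervals, and remove them from $R$. The term is built in $O(\log n)$ rounds and time $\tilde O(|B|)$. Given adjacency lists instead of queries, a round takes time $O(n+m)$ by lexicographic sorting.

**Updates.** A phase starts with one term, for $B=V$. At the $t$-th edge update of the phase, add or subtract a term for that edge. Let $2^h$ be the largest power of two dividing $t$, and let $B$ be the set of endpoints of the last $2^h$ edge updates. Replace the terms accounting for these updates by two terms: the current matrix on $B$, minus the matrix on $B$ before these updates.

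Both can be built as above, since the first matrix is the sum of all terms and the second is the sum of the older terms. This takes time $\tilde O(2^h)$, which is $\tilde O(1)$ amortized. There remain $O(\log n)$ terms. ∎

## 5 Sparse flips of a growing set

We now maintain a flip of small degree, while creating few terminals. Fix an integer $K\geq2$, and set $\theta=\lceil\gamma K\log n\rceil$ and $\Delta=7\theta$.

**Lemma 8.** *One can maintain sets $T\subseteq W\subseteq V$, initially empty, the partition $\mathcal P_T$, and a $T$-flip $F$ of $G[W]$ of degree at most $\Delta$, under the following operations:*

- *inserting a vertex into $W$;*
- *pinning a vertex of $W$, that is, adding it to $T$;*
- *updates of $G$ whose vertices lie in $T$, which require no work.*

*The structure may also add terminals on its own, which we call* born. *Barring bad events, at every moment at most $3|W|/K+\gamma\log n$ terminals have been born, and the total time spent is $\tilde O(|W|\cdot K^{O(1)})$.*

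*Proof.* Each inserted vertex is *sampled* with probability $1/K$, and is then born at the end of its insertion.

For each pair $u,v\in V$, it is a bad event that none of the first $\theta$ inserted vertices distinguishing $u$ and $v$ is sampled. Here we use the graph at the creation of the structure; neighborhoods of non-terminals do not change afterwards. For each $s$, it is a bad event that more than $2s/K+\gamma\log n$ of the first $s$ inserted vertices are sampled. Both have probability at most $n^{-\gamma}$, even if the insertions are chosen adaptively. Barring bad events, we have:

$(*)$ Two non-terminals with the same trace on $T$ are distinguished by at most $\theta$ vertices of $W$.

**Balanced flips.** We keep $F$ *balanced*, meaning that at most half of the entries of each block are 1. Define
$$\operatorname{err}(v)=\sum_{A\in\mathcal P_T}\min\big(|A\cap N(v)|,\ |A\setminus N(v)|\big).$$
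Replacing $N(v)$ by $F(v)$ gives the same sum, so $\operatorname{err}(v)\leq|F(v)|$. Refining the partition does not increase $\operatorname{err}(v)$, and inserting another vertex increases it by at most one. When $F$ is balanced,
$$|F(v)|\leq3\operatorname{err}(v)+4\theta.\tag{2}$$

Indeed, the parts $A$ with $|F(v)\cap A|\leq\frac34|A|$ contribute at most $3\operatorname{err}(v)$. For any other part $A$, a uniformly random $v'$ in the part of $v$ has on average $|F(v')\cap A|\leq\frac12|A|$. So on average $F(v)$ and $F(v')$ differ on at least a quarter of $A$. They differ exactly on the vertices of $W$ that distinguish $v$ and $v'$. By $(*)$, these parts have total size at most $4\theta$.

**Representation.** We store each part as a sequence in a balanced tree. Using Lemma 7, we keep three lists: the vertices of $W$, the vertices of $T$ in order of addition, and the pairs of consecutive vertices within parts. The non-terminal parts are stored in a search tree, ordered lexicographically by trace on $T$. One comparison takes one query, and a new terminal only refines this order.

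**Pinning $y$.** Make $y$ a singleton, and split each part $A$ by moving $A\cap F(y)$ to a new part. This is the same as splitting by $N(y)$. Erase the row and column of $y$ in $F$. Then *rebalance*, by complementing every block with more than half of its entries equal to 1.

**Inserting $w$.** Search for the trace of $w$ on $T$.

- If it is the trace of a non-terminal $z\in W$, list the vertices of $W$ that distinguish $w$ and $z$. Add $w$ to the part of $z$. Its row in $F$ is that of $z$, changed at the listed vertices, with $F(w,w)=F(z,z)$. Then rebalance.
- Otherwise $w$ forms a new part. List the consecutive pairs that $w$ distinguishes; there are at most $2\operatorname{err}(w)$ of them. From these, obtain the smaller side of each part split by $N(w)$, and let $F(w)$ be the union of these sides. This flip is balanced. If $|F(w)|>\Delta$, pin $w$ at once.

After either operation, while some vertex has degree more than $\Delta$, pin it. Terminals stay isolated in $F$, so this terminates. All vertices pinned because of their degree count as born.

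**Number of births.** By (2), a vertex $v$ of degree more than $\Delta$ has $\operatorname{err}(v)>\theta$. Consider the potential $\sum_A|A|\log|A|$. An insertion increases it by at most $\log n+2$, and pinning $v$ decreases it by at least $\operatorname{err}(v)$. Hence at most $|W|(\log n+2)/\theta\leq|W|/K$ vertices are born because of their degree. Adding the sampled vertices gives the stated bound.

**Running time.** Leave aside a new vertex that is pinned at once. Throughout an operation, every other vertex has $\operatorname{err}\leq2\Delta$. By (2), degrees are then at most $7\Delta$ before and after each rebalancing.

An unbalanced block thus has both sides of size less than $14\Delta$, and one of its sides has just changed. We find all such blocks by scanning the rows of the changed parts of size less than $14\Delta$. Pinning $y$ therefore takes time $\tilde O((|F(y)|+1)\Delta^{O(1)})$.

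For the vertices pinned at once, $|F(w)|=\operatorname{err}(w)$, and the potential bounds the sum of these values by $|W|(\log n+2)$. Every other insertion or pinning takes time $\tilde O(\Delta^{O(1)})$, and there are at most $2|W|$ of them. ∎

## 6 Exact types in graphs of bounded degree

Gaifman locality gives a locally computable refinement of the partition into types, but this refinement depends on formulas of higher rank. Saturated chains do not preserve those. We thus need the partition itself.

In this section, $F$ is a loopless graph on at most $n$ vertices, of degree at most $\Delta$, where $\Delta\geq2$. It comes with vertex subsets $D_1,\dots,D_k$. Each vertex has a label of $O(\Delta)$ words, and the number of distinct labels is not bounded.

An *assignment at depth $t$* is a map $\bar a\colon I\to V(F)$ with $I\subseteq\{t+1,\dots,k+1\}$. We write $\bar a_J$ for its restriction to $J$, and $\bar ac$ for its extension by $t\mapsto c$. For assignments with the same domain, $\bar a\sim_0\bar b$ means that they have the same labels, equalities, and adjacencies. We write $\bar a\sim_t\bar b$ if $\bar a\sim_{t-1}\bar b$ and every $c\in D_t$ has some $c'\in D_t$ with $\bar ac\sim_{t-1}\bar bc'$, and conversely. On single vertices, $\sim_k$ is the game whose rounds are played in $D_k,\dots,D_1$.

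A *modification* adds an isolated vertex, adds or deletes an edge, changes a label, or adds a vertex to some $D_t$.

**Lemma 9.** *One can maintain a code for each vertex, such that $u\sim_kv$ if and only if $u$ and $v$ have the same code. Codes have size $\Delta^{2^{O(k)}}$, and a modification takes time $\Delta^{2^{O(k)}}\log n$.*

*Proof.* We use inclusion–exclusion modulo 2 to cancel everything that is not local.

For a nonempty assignment $\bar a$ with domain $I$, let $\kappa_0(\bar a)$ be the label of its entry if $|I|=1$. If $|I|=2$ and the two entries are equal or adjacent, let it record which. In all other cases it is *void*. For $t\geq1$, define
$$\pi(\bar a,c)=\{(J,\kappa_{t-1}(\bar a_Jc)):\ J\subseteq I,\ \kappa_{t-1}(\bar a_Jc)\text{ is not void}\},$$
$$\Pi(\bar a)=\{\pi(\bar a,c):c\in D_t\},\qquad\kappa_t(\bar a)=\Big(\kappa_{t-1}(\bar a),\ \mathop{\triangle}_{J\subseteq I}\Pi(\bar a_J)\Big).$$
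Here $\triangle$ is the symmetric difference, and $\pi$ and $\Pi$ are also defined for the empty assignment. The value $\kappa_t(\bar a)$ is void if its first component is void and its second is empty. Sets are stored as sorted lists. We call $\pi(\bar a,c)$ a *profile*; it always has an entry for $J=\emptyset$. The code of $v$ is $\kappa_k(k+1\mapsto v)$.

**Exactness.** We show by induction that $\bar a\sim_t\bar b$ if and only if $\kappa_t(\bar a_J)=\kappa_t(\bar b_J)$ for all nonempty $J\subseteq I$. This is clear for $t=0$.

If $\bar a\sim_{t-1}\bar b$, then by induction $\bar ac\sim_{t-1}\bar bc'$ is equivalent to $\pi(\bar a,c)=\pi(\bar b,c')$. So $\bar a\sim_t\bar b$ means that $\bar a\sim_{t-1}\bar b$ and $\Pi(\bar a)=\Pi(\bar b)$. The last equality is equivalent to $\Pi(\bar a_J)=\Pi(\bar b_J)$ for all $J$, since the profiles of $\bar a_J$ are restrictions of those of $\bar a$. For $J=\emptyset$ this always holds. By Möbius inversion, these equalities are equivalent to the equalities of the symmetric differences, as required.

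**Locality.** We define graphs $F=F_0\subseteq\dots\subseteq F_k$ in which closed neighborhoods have size at most $b_t$, where $b_0=\Delta+1$ and $b_t=(k+1)b_{t-1}^3$.

At depth $t$, a *class* is the set of all $c\in D_t$ with a given value of $\kappa_{t-1}(t\mapsto c)$. It is *small* if it has at most $(k+1)b_{t-1}$ vertices. Two distinct vertices are adjacent in $F_t$ if their closed neighborhoods in $F_{t-1}$ intersect, or meet a common small class.

We claim that $\kappa_t(\bar a)$ is void unless the entries of $\bar a$ induce a connected subgraph of $F_t$. This is clear for $t=0$. Otherwise, let $I=I'\uplus I''$ with both sides nonempty, and with no equality or $F_t$-edge between their entries. Then $\kappa_{t-1}(\bar a)$ is void by induction.

Let $X'$ and $X''$ be the closed neighborhoods of the two sides in $F_{t-1}$; they are disjoint. By induction, if $c\notin X''$ then $\pi(\bar a_J,c)=\pi(\bar a_{J\cap I'},c)$ for all $J$. The symmetric statement holds for $X'$.

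Fix a profile $p$, and let $Z$ be the set of $c\in D_t$ such that $\pi(\bar a_J,c)=p$ for some $J$. If $Z$ misses $X''$, then whether $p\in\Pi(\bar a_J)$ depends only on $J\cap I'$. So $p$ cancels in the symmetric difference. The same holds if $Z$ misses $X'$.

Suppose that $Z$ meets both. Then all index sets in $p$ lie in both $I'$ and $I''$, so $p$ only has its entry for $\emptyset$. That entry specifies a class containing $Z$, which is not small because there is no $F_t$-edge between the sides. This class has a vertex $c$ outside $X'\cup X''$, and $\pi(\bar a_J,c)=p$ for every $J$. Again $p$ cancels, which proves the claim.

**Maintenance.** For each $t$ we store $F_t$, the classes in a dictionary, and the non-void values of $\kappa_t$. Let $X$ be the closed neighborhood of $\bar a$ in $F_{t-1}$. Every $c\notin X$ has the same profile for all $J$, consisting only of its entry for $\emptyset$, and such a profile cancels.

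Hence $\kappa_t(\bar a)$ can be computed from $\kappa_{t-1}(\bar a)$, from the values $\kappa_{t-1}(\bar a_Jc)$ for $c\in X\cap D_t$, and from knowing which classes are contained in $X$. Those classes are small. By induction, all values have size $\Delta^{2^{O(k)}}$.

After a modification, we process $t=0,\dots,k$ in turn; depth 0 is immediate. Let $Y$ contain the modified vertices, and the vertices involved in a changed edge of $F_{t-1}$ or a changed value of $\kappa_{t-1}$. Add to $Y$ the members of every changed class that is small before or after the change.

An edge of $F_t$ or a value of $\kappa_t$ can change only if it involves a vertex in the old or new closed $F_{t-1}$-neighborhood of $Y$. We recompute these edges, and then these values for the assignments that are connected in the old or new $F_t$. Each depth multiplies the number of changes by at most $\Delta^{2^{O(k)}}$, which gives the stated time. ∎

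## 7 Dynamic FO model checking

We prove the following statement, from which Theorems 1 and 2 will follow.

**Theorem 10.** *There is a Las Vegas algorithm that, given $G$, $\varphi$, and $C$, maintains whether $G\models\varphi$ under updates. If $G$ has type growth at most $C$ at all times, then the initialization and the first $t$ updates take expected total time $\tilde O(n+m+t)$.*

### 7.1 The levels

Let $\tau=\lceil2\gamma\log n\rceil$. We assume $n\geq\tau$, since otherwise brute force is fast enough. Let $L\geq1$ be least with $2^{L-1}\tau\geq n$, and set
$$\tau_i=2^{L-i}\tau,\qquad S=(C+1)^q(2L+5),\qquad K=6S.$$
The data structure has levels $1,\dots,L$. An *epoch* of level $i$ consists of $\tau_i$ consecutive updates, after which the level is emptied. Thus levels $i+1,\dots,L$ are emptied whenever level $i$ is. The phases are the epochs of level 1.

Level $i$ holds an instance $(W^i,T^i,F^i)$ of Lemma 8, and sets of *representatives* $R^i_1,\dots,R^i_q\subseteq W^i$. We write
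$$U^i_j=T^i\cup R^i_1\cup\dots\cup R^i_j\qquad(0\leq j\leq q),$$
and $U^0_j=V$ for all $j$. Vertices of $R^i_j$ will always be chosen in $U^{i-1}_j$.

To *propagate* is to apply the following two rules, using queues, for as long as possible.

- Insert into $W^i$ a vertex of $U^{i-1}_q\setminus W^i$.
- For $i\geq2$, pin at level $i-1$ a vertex of $T^i\setminus T^{i-1}$.

The second rule is legal because $T^i\subseteq W^i\subseteq U^{i-1}_q\subseteq W^{i-1}$. After propagating, we have
$$W^i=U^{i-1}_q\qquad\text{and}\qquad U^i_j\subseteq U^{i-1}_j\quad\text{for all }i,j.\tag{3}$$

For each $j\in[q]$, level $i$ also holds an instance of Lemma 9, with $k=q-j$. Its graph is $F^i$ without its loops, and its rounds are played in $U^{i-1}_{j+1},\dots,U^{i-1}_q$. Writing $U=U^i_{j-1}$, a vertex of $U$ is labeled by its own name. Any other vertex $v$ is labeled by its colors, the name of its part in $\mathcal P_{T^i}$, and the set $F^i(v)\cap U$.

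We pass the net changes to these instances at the end of each propagation. Edge deletions go first, so that degrees stay at most $\Delta$.

A *defect at $(i,j)$* is a class of $\sim_{q-j}$ in this instance that meets $U^{i-1}_j$ but not $U^i_j$. We maintain the defects with a dictionary indexed by codes.

**Lemma 11.** *Suppose that (3) holds and that there is no defect at the levels before $i$. Then the defects at $(i,j)$ correspond exactly to the $(q-j)$-types of $G$ over $U^i_{j-1}$ that miss $U^i_j$. In particular, if level $i$ has no defect either, its chain is saturated.*

*Proof.* By induction on $i$, the chain of level $i-1$ is saturated; this is trivial for level 0. Let $U=U^i_{j-1}$.

Since $T^i\subseteq U$ and $F^i$ is a $T^i$-flip, two vertices have the same label exactly when they have the same $0$-type over $U$. Moreover, the labels of two vertices determine whether $E$ and $F^i$ agree on them. So $\sim_0$ is the restriction of $\equiv^U_0$ to $W^i$. By (3) and Lemma 4(2), the relations $\sim_{q-j}$ and $\equiv^U_{q-j}$ then coincide on $U^{i-1}_j$.

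Finally, every $(q-j)$-type over $U$ contains a $(q-j)$-type over $U^{i-1}_{j-1}$, and therefore meets $U^{i-1}_j$. ∎

### 7.2 The algorithm

To *repair* the structure, first propagate. Then, while there is a defect, choose one with $(i,j)$ lexicographically least. Add one of its vertices in $U^{i-1}_j$ to $R^i_j$, and propagate again. Repair terminates because sets only grow.

We initialize by repairing the empty structure. An update is processed as follows.

1. For $i=1,\dots,L$ in turn, pin the vertices of the update at level $i$, and propagate.
2. Perform the update in $G$ and in the structure of Lemma 7. It takes place among terminals of every level, so all flips and labels remain valid.
3. Empty the levels whose epoch ends, and repair.
4. Evaluate $\varphi$ by brute force, with each $x_j$ ranging over $U^L_j$.

By Lemma 11 and Lemma 4(1), the answer is correct.

### 7.3 Running time

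**Lemma 12.** *At all times, $|U^i_q|+1\leq(C+1)^q(|T^i|+1)$.*

*Proof.* By Lemma 11, a vertex added to $R^i_j$ has a different $(q-j)$-type over $U^i_{j-1}$ from all earlier vertices of $R^i_j$. By Observation 3, these types remain different until the end of the epoch. Hence $|R^i_j|\leq C(|U^i_{j-1}|+1)$, and so $|U^i_j|+1\leq(C+1)(|U^i_{j-1}|+1)$. ∎

Born terminals are passed back to earlier levels. There they create representatives, which may cause further births. The next lemma shows that this feedback stays bounded.

**Lemma 13.** *Barring bad events, at most $\tau_i$ terminals are born at level $i$ in each of its epochs, and $|U^i_q|\leq S\tau_i$ and $|W^i|\leq S\tau_i$ at all times.*

*Proof.* Consider any moment up to which the bound on births holds at every level. A terminal of level $i$ is either a vertex of an update of the current epoch, or was born during this epoch at some level $a\geq i$. An epoch of level $i$ contains $\tau_i/\tau_a$ epochs of level $a$. Thus
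$$|T^i|\leq2\tau_i+\sum_{a\geq i}\frac{\tau_i}{\tau_a}\,\tau_a\leq(L+2)\tau_i.$$
By Lemma 12, we get $|U^i_q|\leq S\tau_i$. For $i\geq2$, we also get
$$|W^i|\leq|U^{i-1}_q|\leq(C+1)^q\big(2(L+2)\tau_i+1\big)\leq S\tau_i,$$
while $|W^1|\leq n\leq\tau_1$.

Now suppose that the next birth occurs at level $i$. By Lemma 8, the number of births in its current epoch, including this one, is at most
$$3S\tau_i/K+\gamma\log n\leq\tau_i/2+\tau/2\leq\tau_i.$$
So the bound on births is never violated. ∎

*Proof of Theorem 10.* We have $K=\tilde O(1)$ and $\Delta=\tilde O(1)$. Assume first that no bad event occurs.

By Lemmas 8 and 13, an epoch of level $i$ spends time $\tilde O(\tau_i)$ on its flip. This also bounds the number of changes to $F^i$ and to the names of parts. During the epoch, the sets $U^i_j$ and $U^{i-1}_j$ only grow, inside a set of size at most $S\tau_i$. Each addition to $U^i_j$ changes $O(\Delta)$ labels. So the instances of Lemma 9 at level $i$ receive $\tilde O(\tau_i)$ modifications, each taking time $\tilde O(1)$.

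Step 4 takes time $\tilde O((S\tau)^q)=\tilde O(1)$. Each vertex occurs in $O(1)$ items per level, so Lemma 7 applies. Summing over the levels, a phase takes time $\tilde O(n)$.

If a phase exceeds this time budget, we abandon the structure and answer by brute force until the phase ends. The next phase then starts from adjacency lists. This costs $O(|\varphi|\,n^{q+3})$ extra time. It can happen only if a bad event occurs in this phase or the previous one. A phase involves $O(n^5)$ possible bad events, each of probability at most $n^{-q-10}$, so the expected extra cost is $O(|\varphi|)$ per phase.

The first setup, including a search tree for the edges of $G$, takes time $\tilde O(n+m)$. The total is therefore $\tilde O(n+m+t)$. ∎

*Proof of Theorems 1 and 2.* Run the algorithm of Theorem 10 with $C=\lceil\log n\rceil$. Let $C_0$ be the bound on type growth given by Theorem 5 or Theorem 6.

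If $\log n\geq C_0$, the expected total time is $(n+m+t)(\log n)^{2^{O(|\varphi|)}}$. Otherwise $n<2^{C_0}$. The time budget and the brute-force fallback then bound the cost of the initialization, and of each update, by a computable function of $C_0$ and $|\varphi|$. ∎

## 8 Conclusion

We have shown that FO model checking on graphs of bounded twin-width can be maintained in polylogarithmic expected amortized time, without any witness. Two questions remain.

**The exponent.** Is update time $f(d,|\varphi|)\cdot\log n$ possible? We do not even obtain an exponent independent of $\varphi$. Lemma 13 needs the birth rate to be smaller than the inverse of the number of levels. This forces flips of polylogarithmic degree, and Lemma 9 raises that degree to a power depending on $\varphi$.

**Determinism and worst-case time.** Randomness is used in two places: to build the orders of Lemma 7, and to ensure property $(*)$ in Lemma 8. Can it be avoided? A worst-case bound would also require spreading the feedback between levels over several updates.
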